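\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\begin{center}
Ergodicity on an Open Set and Positive Metric Entropy\\
in a Forced Duffing Equation

\bigskip

Claude. Autonomous unpublished manuscript
\end{center}

\section{Abstract}

We consider the equation
\[
\varepsilon^{2}u''=u^{3}-\lambda u+g(t)
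\]
with $g$ of period $2\pi$. For $g=\cos t$ and $\lambda\geq\lambda_{0}=3/2^{2/3}$, Ai and Hastings found uncountably many chaotic solutions. We show that chaos can fill a whole region of the phase plane. Given $\lambda\geq\lambda_{0}$ and $\eta>0$, for every sufficiently small $\varepsilon$ there is a smooth $g$ with $|g(t)-\cos t|<\eta$ whose period map has a bounded invariant open set on which it is ergodic, and in fact Bernoulli, with respect to area. Almost every solution starting in this set has Lyapunov exponent at least $\log5$ per period. In particular the equation has positive metric entropy. The proof uses the poles of the solutions in complex time.

\section{\label{sec1}Introduction}

This paper concerns the size of the set of chaotic solutions of
\begin{equation}
\varepsilon^{2}u''=u^{3}-\lambda u+g(t), \label{duf}
\end{equation}
where $\varepsilon$ and $\lambda$ are positive and $g$ is $2\pi$-periodic. Solutions of (\ref{duf}) are the steady states of a bistable reaction-diffusion equation of the kind studied by Angenent, Mallet-Paret and Peletier \cite{ampp}. For $g=\cos t$, $\lambda\geq\lambda_{0}=3/2^{2/3}$ and $\varepsilon\leq\frac14$, Ai and Hastings \cite{ah} used shooting to attach a bounded solution to each of uncountably many symbol sequences. For this and related equations, layers and spikes were analyzed further in \cite{ach}, rapidly oscillating chaotic solutions were found in \cite{fmt}, and topological horseshoes were constructed in \cite{bdp}.

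\bigskip

These theorems leave open whether a solution chosen at random has any chance of being chaotic. The solutions in \cite{ah} start on the line $u'(0)=0$, and a hyperbolic horseshoe has zero area. The period map of (\ref{duf}) preserves area, and the question is whether its Lyapunov exponent can be positive on a set of positive area. By Pesin's formula \cite{pes}, this asks whether the metric entropy can be positive. As far as we know, this has not been shown for any undamped Duffing equation with periodic forcing.

\bigskip

We prove that it can happen, and in a strong form. Let $\lambda\geq\lambda_{0}$ and fix any uniform neighborhood of the cosine. Theorem \ref{main} gives, for each small $\varepsilon$, a smooth $g$ in this neighborhood for which the period map has an invariant disc with three holes. On this region it is Bernoulli and has positive exponent almost everywhere, so the region contains no elliptic islands at all. The same is true, for every $\lambda>0$, near $g=0$. The forcing has to be constructed, and we make no claim about the cosine itself.

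\bigskip

There is a long line of work on the corresponding question for maps. Katok \cite{kat} built Bernoulli diffeomorphisms of surfaces, and Przytycki \cite{prz} built chaotic regions bounded by saddle connections. Donnay and Liverani \cite{dl} obtained ergodic flows from specially shaped potentials on the torus. Berger and Turaev \cite{bt} showed that a chaotic region can be created near any elliptic point by a $C^{\infty}$-small change of the map. Analytic examples are in \cite{ber}, and convex billiards are treated in \cite{bil}. Two recent preprints \cite{oai}, \cite{sli} give positive metric entropy for the standard map at large parameters.

\bigskip

Our plan is that of \cite{bt}. One takes a model whose chaos survives every small perturbation which leaves four circles invariant, approximates the model, and then restores the invariance of the circles exactly. The model and its robustness are essentially from \cite{bt}, and approximation by shears is due to Turaev \cite{tur}. Approximate control of Hamiltonian flows, for other systems, is studied in \cite{kps}.

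\bigskip

The new difficulty is the exact step. In \cite{bt} the map may be composed with an arbitrary smooth shear. In (\ref{duf}) the nonlinearity is fixed, the period map is analytic whatever $g$ is, and the operator taking a change in $g$ to the change in the map is infinitely smoothing. We complexify the circles, and arrange that the solutions starting on the boundary of a thin complex neighborhood of them have poles at known complex times. The residue at such a pole picks out a single value of the forcing. On that neighborhood the operator therefore behaves like a Cauchy integral, and it can be inverted. That singularities in complex time govern the splitting of separatrices is a familiar idea; see \cite{gel}. Here they are used to remove a splitting.

\bigskip

The parameter $\varepsilon$ enters only at the end. Section \ref{sec2} is about maps, section \ref{sec3} is about a rescaled equation on long time intervals, and the main theorem is stated and proved in section \ref{sec4}. Section \ref{sec5} discusses what remains open and reviews the argument.

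\section{\label{sec2}Results for area-preserving maps}

Throughout, ``area-preserving'' means having Jacobian $1$, for real or for holomorphic maps. A function or map is \emph{symmetric} if it commutes with complex conjugation. Near a circle with center $X_{0}$ and radius $R$ we use the coordinates
\[
I=\tfrac12\left(|X-X_{0}|^{2}-R^{2}\right),\qquad\alpha=\text{polar angle about }X_{0}.
\]
They extend holomorphically to a complex neighborhood of the circle, and $dx\wedge dy=dI\wedge d\alpha$.

\subsection{A model with an ergodic region}

The matrix $A=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ has eigenvalues $3\pm2\sqrt2$. It acts on $\R^{2}/\mathbb{Z}^{2}$ and fixes the four points with $X=-X$. Let $\mathbb{T}^{\ast}$ be the torus with these points removed.

\begin{proposition}
\label{model}There are a closed round disc $D$, a compact region $\Omega\subset D$ bounded by four disjoint round circles $\Gamma_{1}=\partial D,\Gamma_{2},\Gamma_{3},\Gamma_{4}$, and a smooth area-preserving embedding $G$ of a neighborhood of $D$, real analytic near $\Gamma=\bigcup\Gamma_{i}$ and with $G(\Gamma_{i})=\Gamma_{i}$, such that the following holds. Let $F$ be a smooth area-preserving embedding, sufficiently close to $G$ in $C^{2}(D)$, with $F(\Gamma_{i})=\Gamma_{i}$ for each $i$. Then $F(\Omega)=\Omega$, and

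(i) on the interior of $\Omega$, $F$ is topologically conjugate to the map induced by $A$ on $\mathbb{T}^{\ast}/\pm1$;

(ii) the upper Lyapunov exponent of $F$ is at least $\log5$ almost everywhere in $\Omega$, and the entropy of $F$ for normalized area on $\Omega$ is at least $\log5$;

(iii) $F$ is Bernoulli, and in particular ergodic, for normalized area on $\Omega$.
\end{proposition}

\begin{proof}
Near each of the four points take polar coordinates $(r,\varphi)$ and let $J=r^{2}/2$. With $e_{\varphi}=(\cos\varphi,\sin\varphi)$, the map $A$ becomes
\[
(J,\varphi)\mapsto\left(J|Ae_{\varphi}|^{2},\ \arg Ae_{\varphi}\right).
\]
This is analytic for all real $J$ and preserves $dJ\wedge d\varphi$. Replace each point by the circle $J=0$ and divide by $X\mapsto-X$, which now acts freely. The quotient is a sphere with four holes, of area $\frac12$. Choose $\Omega$ with this area. By Moser's theorem on volume forms \cite{mos1}, there is an area-preserving diffeomorphism of the quotient onto $\Omega$ which near the boundary takes $(J/2,2\varphi)$ to $\pm(I,\alpha)$. It carries $A$ to a map $G$ of $\Omega$ which continues analytically across $\Gamma$. Extend $G$ over each hole as a diffeomorphism, and use Moser's theorem inside the hole to make it preserve area.

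\bigskip

Now let $F$ be as stated. Clearly $F(\Omega)=\Omega$. Lift $F\circ G^{-1}$ to a map $\Phi$ of the blown-up torus which is $C^{2}$-close to the identity. Since $\Phi$ preserves $J=0$, near this circle it has the form $(J,\varphi)\mapsto(Ja,\varphi+b)$, where the functions $a-1$ and $b$ are $C^{1}$-small. In orthonormal polar frames for the flat metric its derivative is
\[
\begin{pmatrix}
\sqrt a+r^{2}a_{J}/(2\sqrt a) & a_{\varphi}/(2\sqrt a)\\
r^{2}\sqrt a\,b_{J} & \sqrt a\,(1+b_{\varphi})
\end{pmatrix}.
\]
So $D\Phi$ is uniformly close to the identity in the flat coordinates of $\mathbb{T}^{\ast}$. Collapsing the circles again, we obtain a homeomorphism $f=\Phi\circ A$ of the torus such that $f-A$ is small in the Lipschitz norm. The contraction proof of structural stability \cite{mos2} needs no more than this. It gives a unique homeomorphism $H$ near the identity with $H\circ f=A\circ H$. By uniqueness $H$ commutes with $X\mapsto-X$, and hence it fixes the four points. This proves (i).

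\bigskip

Let $v_{u},v_{s}$ be the components of a vector along the eigenvectors of $A$. On $\mathbb{T}^{\ast}$, $Df$ preserves the cone $|v_{s}|\leq|v_{u}|$ and there multiplies $|v_{u}|$ by at least $5$. The same holds for $Df^{-1}$ with the roles exchanged. Almost every orbit returns infinitely often to some compact subset of the interior of $\Omega$, on which the flat and the Euclidean metrics are comparable. This gives the bound on the exponent, and Pesin's formula completes (ii).

\bigskip

For (iii) we use Hopf's argument, with two further facts from \cite{pes}. Where the exponents are nonzero, almost every point has local stable and unstable manifolds, and these form absolutely continuous families. If in addition every power of the map is ergodic, then the map is Bernoulli.

The map $H$ takes the local stable manifold of a typical point $X$ to a segment about $H(X)$ in a stable line of $A$. By recurrence, infinitely many of the corresponding segments at the points $f^{n}(X)$, $n>0$, extend a fixed distance on both sides. Pulling them back, we see that $H$ maps the global stable manifold of $X$ onto the whole stable line.

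Fix a power of $f$ and a continuous function, and let $\psi^{+}$ and $\psi^{-}$ be its forward and backward time averages. By absolute continuity there is a local unstable manifold $W$ on which $\psi^{+}=\psi^{-}$ outside a set $W_{0}$ of zero length, and $\psi^{-}$ is constant on $W$. Now $H(W)$ is an unstable segment of $A$, which every stable line meets. So the global stable manifold of almost every point meets $W$, and by the cone estimates it does so transversally. By absolute continuity again, the points whose stable manifolds meet $W_{0}$ have zero area. Since $\psi^{+}$ is constant along stable manifolds, it is constant almost everywhere. Thus every power is ergodic, and (iii) follows.
\end{proof}

\subsection{Approximation by shears}

Let $\cP$ be the group of maps of $\C^{2}$ generated by the real affine area-preserving maps and the shears $(x,y)\mapsto(x,y+\psi(x))$, with $\psi$ entire and symmetric. We need Turaev's approximation theorem with a little control in the complex domain.

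\begin{lemma}
\label{approx}Let $\Phi$ be a smooth area-preserving embedding of a neighborhood of a closed round disc $D'$, real analytic near a compact set $\Gamma$, possibly empty, in the interior of $D'$. Then there are a complex neighborhood $\mathcal{N}$ of $\Gamma$ and a sequence in $\cP$ which converges to $\Phi$ in $C^{2}(D')$ and uniformly on $\mathcal{N}$.
\end{lemma}

\begin{proof}
A real polynomial in two variables is a sum of polynomials in real linear forms, and the Hamiltonian flow of each summand lies in $\cP$. By the product formula for flows, the time-one map of a time-dependent real polynomial Hamiltonian is a limit of maps in $\cP$, locally uniformly on the open subset of $\C^{2}$ where it is defined.

After composing with affine maps we may assume that $D'$ is centered at $0$, $\Phi(0)=0$ and $D\Phi(0)=\id$. The isotopy $\Phi(sX)/s$, $0\leq s\leq1$, is generated by a smooth Hamiltonian. Approximating this by polynomials, we get $P\in\cP$ as close to $\Phi$ as we like in $C^{2}$ on a slightly larger disc.

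The map $\Phi_{1}=P^{-1}\circ\Phi$ is then close to the identity. So it is the case $s=1$ of an isotopy $(x,y)\mapsto(x_{1},y_{1})$ given by a generating function $S$:
\[
x_{1}=x+sS_{y_{1}}(x,y_{1}),\qquad y=y_{1}+sS_{x}(x,y_{1}).
\]
The Hamiltonian of this isotopy is $H_{s}(x_{1},y_{1})=S(x,y_{1})$. The real neighborhood of $\Gamma$ on which $\Phi_{1}$ is analytic does not depend on $P$. Hence, for a good enough $P$, the isotopy moves $\Gamma$ within a compact set near which $H_{s}$ is analytic, jointly in all its variables.

Cut $H_{s}$ off away from the images of $D'$ and convolve it with Gaussians of small variance. The convolutions are entire and converge to $H_{s}$ in $C^{3}(\R^{2})$. They also converge uniformly on a complex neighborhood of the compact set, as one sees by pushing the domain of integration into $\C^{2}$ there. Both limits are uniform in $s$. Replace the convolutions by Taylor polynomials, apply the first paragraph, and compose with $P$.
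\end{proof}

\begin{remark}
For $F$ as in Proposition \ref{model}, the circles $\Gamma_{i}$ consist of saddle connections. By Ushiki's theorem \cite{ush} an automorphism of $\C^{2}$ has none. So no map in $\cP$ can serve as $F$, however good the approximation.
\end{remark}

\section{\label{sec3}Results for the rescaled equation}

If we measure $u$ in units of $\sqrt\lambda$ and $t$ in units of $\varepsilon\sqrt{2/\lambda}$, then (\ref{duf}) becomes
\begin{equation}
u''=2u^{3}-2u+p(t),\qquad p=2\lambda^{-3/2}g. \label{res}
\end{equation}
The period is now of order $1/\varepsilon$. For $p=0$ there are saddles at $u=\pm1$, joined by the solutions $\tanh(t+\theta)$, and a center at $u=0$.

\bigskip

Fix $\eta_{1}>0$, and let $e,e'\in\{-1,0,1\}$. A \emph{block} from $e$ to $e'$ is a family of smooth real forcings $p_{\delta}$, given for all small $\delta>0$, with these properties: $p_{\delta}$ is defined on an interval of length $L+n\log(1/\delta)$, where $L$ and the integer $n\geq0$ are constants; it vanishes near the ends; and $|p_{\delta}|<\eta_{1}$. The \emph{map} of the block takes the initial value of $(u-e,u')/\delta\in\C^{2}$ to the final value of $(u-e',u')/\delta$. Where defined, it is holomorphic, symmetric and area-preserving. Placing blocks end to end composes their maps.

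\subsection{Affine maps}

\begin{lemma}
\label{affine}For any $e,e'$ and any real affine area-preserving map, there is a block from $e$ to $e'$, of fixed length, whose map converges to the given one locally uniformly on $\C^{2}$ as $\delta\rightarrow0$.
\end{lemma}

\begin{proof}
Let $u_{0}$ be a smooth real function on a compact interval, equal to $e$ near the left end and to $e'$ near the right end. Call it admissible if $p=u_{0}''-2u_{0}^{3}+2u_{0}$ satisfies $|p|<\eta_{1}$. Then $p$ is a block, and its map tends to the fundamental matrix of $v''=(6u_{0}^{2}-2)v$.

For $0<\nu<\eta_{1}$ the damped equation $u''=2u^{3}-2u-\nu u'$ has solutions from $\pm1$ to $0$ with $|u'|\leq1$. Cutting them off far out, and reversing time if we wish, we get admissible functions from $\pm1$ to $0$ and back. So it is enough to treat $e=e'=0$.

The matrices obtained in this case form a semigroup. Taking $u_{0}=0$ shows that it contains the group $O$ of fundamental matrices of $v''=-2v$, which is conjugate to $SO(2)$. Next take $u_{0}=c\phi$, where $\phi$ is a bump on a short interval. The logarithmic derivative of the matrix with respect to $c^{2}$, at $c=0$, is close in direction to the nilpotent matrix $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. It is therefore not tangent to $O$, and the semigroup is larger than $O$. In coordinates for which $O=SO(2)$, the singular value decomposition shows that it contains some $B=\mathrm{diag}(b,1/b)$ with $b>1$. As $R$ runs through $SO(2)$, the norm of $B^{n}RB^{n}$ takes every value in $[1,b^{2n}]$. Hence the semigroup is all of $SL(2,\R)$.

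Finally, a forcing $\delta b(t)$ applied while $u_{0}=0$ gives $v''=-2v+b(t)$ in the limit, and this produces any translation.
\end{proof}

\subsection{Passage along the separatrix}

Fix $a>4$ and a real $\chi\in C_{c}^{\infty}(-a-2,a+2)$ which equals $1$ on $[-a-1,a+1]$. For complex $t$ with $|\Re t|\leq a+1$ we also put $\chi=1$. Given $\kappa>0$, define $T$ by $\delta^{2}e^{4T}=\kappa$. We always take $\delta$ so small that $T\geq a+2$. A \emph{passage} is the block from $-1$ to $1$ given by
\[
p=\delta^{2}\chi(t)k(t),\qquad-T\leq t\leq T,
\]
where the function $k$ is at our disposal. In it we use the variables $(\theta,q)$ defined by
\[
u=\tanh\xi,\qquad u'=\sech^{2}\xi+\delta^{2}q\cosh^{2}\xi,\qquad\xi=t+\theta.
\]
Then $du\wedge du'=\delta^{2}d\theta\wedge dq$. Since $w=u'-1+u^{2}$ satisfies $w'=2uw+p$, as in the theory of the second Painlev\'{e} equation, (\ref{res}) becomes
\begin{equation}
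\theta'=\delta^{2}q\cosh^{4}\xi,\qquad q'=\chi k\sech^{2}\xi-2\delta^{2}q^{2}\cosh^{3}\xi\sinh\xi. \label{pass}
\end{equation}
This is a Hamiltonian system. We write $\Pi_{k}$ for its map from $t=-T$ to $t=T$.

\bigskip

Define two area-preserving maps by
\[
E_{+}(\theta,q)=\left(\tfrac12e^{2\theta},\ qe^{-2\theta}\right),\qquad E_{-}(\theta,q)=\left(-\tfrac12e^{-2\theta},\ qe^{2\theta}\right).
\]
As $\delta\rightarrow0$ with $\kappa$ fixed, the value of $(u\pm1,u')/\delta$ at $t=\mp T$ tends to
\[
\begin{pmatrix}4\kappa^{-1/2}&0\\ \pm8\kappa^{-1/2}&\kappa^{1/2}/4\end{pmatrix}E_{\pm}(\theta,q),
\]
locally uniformly in $(\theta,q)$. By Lemma \ref{affine} we can cancel these two matrices with a block from $0$ to $-1$ before the passage and a block from $1$ to $0$ after it. We call the result a \emph{framed passage}. Its map has the form
\begin{equation}
E_{+}^{\delta}(Z)\mapsto E_{-}^{\delta}(\Pi_{k}(Z)), \label{frame}
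\end{equation}
where $E_{\pm}^{\delta}$ are symmetric, holomorphic and area-preserving, do not depend on $k$, and converge locally uniformly to $E_{\pm}$.

The effect of $k$ is described to first order by the Melnikov potential
\[
Mk(\theta)=\int\chi(t)k(t)\tanh(t+\theta)\,dt .
\]

\begin{lemma}
\label{dense}Every symmetric entire function is a uniform limit, on $|\theta|\leq\frac12$, of functions $Mk+b$, where $k$ is a real polynomial and $b$ is a real constant.
\end{lemma}

\begin{proof}
By Weierstrass's theorem we may allow any continuous $k$. Derivatives of approximate identities then give, in the limit, every derivative of $\tanh\theta$. The $n$th derivative is a polynomial of degree $n+1$ in $\tanh\theta$, so with the constants we obtain all real polynomials in $\tanh\theta$. These approximate every power of $\theta$, because $|\tanh\theta|\leq\tan\frac12<1$ on the disc.
\end{proof}

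\begin{proposition}
\label{attain}Given $P\in\cP$, a ball in $\C^{2}$ and $\gamma>0$, there is a block from $0$ to $0$ whose map is within $\gamma$ of $P$ on the ball for all small $\delta$.
\end{proposition}

\begin{proof}
The property is preserved under composition, so by Lemma \ref{affine} we need only treat a shear $(x,y+\psi(x))$. Let $L_{\pm}(x,y)=(\pm\frac12+\mu x,\ y/\mu)$. Then
\[
L_{\pm}^{-1}\circ E_{\pm}(\mu x,y/\mu)=\left(\pm\frac{e^{\pm2\mu x}-1}{2\mu},\ ye^{\mp2\mu x}\right),
\]
which tends to $(x,y)$ locally uniformly as $\mu\rightarrow0$. Fix a small $\mu$. By Lemma \ref{dense}, choose $k$ so that $(Mk)'(\theta)$ is close to $\psi(\theta/\mu)/\mu$ for $|\theta|\leq\frac14$. Since $\int_{-T}^{T}\delta^{2}e^{4|t|}dt\leq\kappa$, (\ref{pass}) gives
\[
\Pi_{k}(\theta,q)=\left(\theta,\ q+(Mk)'(\theta)\right)+O(\kappa)
\]
for $|\theta|\leq\frac14$ and bounded $q$, uniformly in $T$. Fix a small $\kappa$. A block for $L_{+}$, followed by the framed passage and a block for $L_{-}^{-1}$, has the required map.
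\end{proof}

\subsection{Continuation past the poles}

When $\Im\theta$ reaches $\pm\frac{\pi}{2}$, a pole of $\tanh(t+\theta)$ reaches the real $t$ axis. If $k$ is holomorphic for $|\Im t|<\rho$, we can continue $Mk$ to $|\Re\theta|<a$, $|\Im\theta|<\frac{\pi}{2}+\rho$ by bending the path so that it passes below $\frac{i\pi}{2}-\theta$ and above $-\frac{i\pi}{2}-\theta$. We now do the same for $\Pi_{k}$, with estimates which hold up to the edge of the domain. The singularities of the forced solutions carry logarithmic terms, but we go on calling them poles.

Fix $b>0$ and let
\[
\mathcal{Z}=\{(\theta,q):|\Re\theta|\leq a-2,\ |\Im\theta|\leq3,\ |q|\leq b\}.
\]
From now on $k$ is a symmetric function on the rectangle $|\Re t|\leq a+2$, $|\Im t|\leq2$, of class $C^{4}$ in the real sense, and $\|k\|$ is its $C^{4}$ norm. We say that $k$ has \emph{width} $\rho$ if it is holomorphic in the part of the rectangle where $|\Im t|<\rho$. Every $k$ is assumed to have width at least $\frac12$.

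\begin{lemma}
\label{pole}If $\kappa+\|k\|$ is small enough, then there are symmetric $C^{2}$ maps $\Pi_{k}:\mathcal{Z}\rightarrow\C^{2}$ and $\Theta_{k}:\mathcal{Z}\rightarrow\C$ with the following properties. The constant $C$ and the required smallness depend only on $a$, $b$ and $\chi$.

(i) $\|\Pi_{k}-\id\|_{C^{2}}+\|\Theta_{k}-\theta\|_{C^{2}}\leq C(\kappa+\|k\|)$, and $|\Pi_{k}-\Pi_{l}|+|\Theta_{k}-\Theta_{l}|\leq C\|k-l\|$.

(ii) Let $k$ have width $\rho\in[\frac12,2]$. On the set where $|\Im\Theta_{k}|<\frac{\pi}{2}+\rho$, the map $\Pi_{k}$ is holomorphic, and is obtained by continuing the solution of (\ref{pass}) from $-T$ to $T$ along a path in $|\Im t|<\rho$ which is real for $|\Re t|\geq a+1$. The same path serves for nearby data and for nearby $k$ of the same width. For real data it is real. On the part of this set where $|\Im\theta|>1.9$, $\Theta_{k}$ is holomorphic too.

(iii) In the situation of (ii), let $\ell$ be holomorphic for $|\Im t|<\rho$, with $|\ell(t)|\leq(\rho-|\Im t|)^{-1/2}$ in the rectangle. Then, along the path,
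\[
\left|\int\chi\ell u\,dt-M\ell(\Theta_{k})\right|\leq C\kappa .
\]
\end{lemma}

\begin{proof}
Write $\phi=\chi k$, with primes on $\phi$ denoting derivatives in the real direction. Take the branch of $\log\cosh\xi$ which is real on the real axis, in the plane cut along the imaginary axis from $\pm\frac{i\pi}{2}$ to $\pm i\infty$. Put
\begin{align*}
m&=q-\phi\tanh\xi+\phi'\log\cosh\xi,\\
Q&=q\cosh\xi=m\cosh\xi+\phi\sinh\xi-\phi'\cosh\xi\log\cosh\xi .
\end{align*}
Then $m=q$ at $t=\pm T$, and (\ref{pass}) becomes
\begin{equation}
\begin{split}
\theta'&=\delta^{2}Q\cosh^{3}\xi,\\
m'&=\phi''\log\cosh\xi-\delta^{2}Q\cosh\xi\left(2Q\sinh\xi+\phi-\phi'\cosh\xi\sinh\xi\right).
\end{split} \label{reg}
\end{equation}
In these variables the singularity at $\xi=\pm\frac{i\pi}{2}$ is integrable.

We solve (\ref{reg}) along the following route, which depends on a number $\beta\in[-\frac{\pi}{2},\frac{\pi}{2}]$. First follow the real axis from $t=-T$ to $t=-a$, and let $\xi_{1}$ be the value of $\xi$ there. Then take $\xi$ as the independent variable, dividing the right sides by $\xi'=1+\delta^{2}Q\cosh^{3}\xi$ and setting $t=\xi-\theta$. Go along the segments from $\xi_{1}$ to $i\beta$ and from $i\beta$ to $\xi_{1}+2a$. At the end $t$ is close to $a$. Return to the variable $t$, go straight to $a$, and follow the real axis to $T$. This makes sense whether or not $k$ is holomorphic along the route.

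The right sides have integrals $O(\kappa)$ and $O(\kappa+\|k\|)$ along the route, as long as $(\theta,m)$ stays near $\mathcal{Z}$. So the solution exists, $\theta$ varies by $O(\kappa)$, and $dt/d\xi=1+O(\kappa)$ on the two segments. By dominated convergence the solution is continuous in $\beta$ up to $\pm\frac{\pi}{2}$. As $\beta$ varies, the final value does not change so long as the route stays where $k$ is holomorphic.

\bigskip

For initial data with $|\Im\theta|\leq1.9$ we define $\Pi_{k}$ by taking $\beta=0.8\Im\theta$. For $\pm\Im\theta\geq1.7$ we take $\beta=\pm\frac{\pi}{2}$. On the overlap the two definitions agree, because all intermediate routes lie in $|\Im t|<0.4$. In the second case let $\Theta^{\ast}$ be the value of $\theta$ at $\xi=\pm\frac{i\pi}{2}$, so that the pole is at $t=\pm\frac{i\pi}{2}-\Theta^{\ast}$. Set
\[
\Theta_{k}=\theta+\omega(\Im\theta)(\Theta^{\ast}-\theta),
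\]
where $\theta$ is the initial value and $\omega$ is smooth and even, with $\omega=0$ on $[0,1.8]$ and $\omega=1$ on $[1.9,\infty)$.

If a segment issuing from $\pm\frac{i\pi}{2}$ is parametrized linearly by $r\in[0,1]$, then $\log\cosh\xi$ is $\log r$ plus a smooth function of $(r,\xi_{1})$. Hence, in both definitions, the first two derivatives of the right sides with respect to $\theta$, $m$ and the ends of the segments also have integrals $O(\kappa+\|k\|)$. The right sides are Lipschitz in $k$, with an integrable constant. Gronwall's inequality now gives (i).

\bigskip

If $|\Im\theta|\leq1.9$, the route lies in $|\Im t|<0.4$ and $\xi$ stays a fixed distance from the poles. Then (ii) is clear, and (iii) holds because $\theta(t)-\Theta_{k}=O(\kappa)$.

By symmetry it remains to consider $\Im\theta>1.9$. For $\beta$ near $\frac{\pi}{2}$, $\Im t$ decreases along the first segment and increases along the second, at rates bounded away from zero. So the route lies in $|\Im t|<\rho$ exactly when its vertex does. For $\beta=\frac{\pi}{2}$ this is the condition $\Im\Theta_{k}<\frac{\pi}{2}+\rho$. It then holds also for slightly smaller $\beta$, nearby data and nearby $k$. Such a route avoids the pole and is a path of analytic continuation. The value of $\theta$ at its vertex is holomorphic in the data and converges locally uniformly to $\Theta_{k}$ as $\beta\rightarrow\frac{\pi}{2}$. This proves (ii).

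By (\ref{reg}), $d\theta/d\xi=O(\kappa|\xi-\frac{i\pi}{2}|^{3})$. Integrating from $\frac{i\pi}{2}$ down to $i\beta$ and then along the segments, we find that on the segments
\[
|\theta-\Theta_{k}|\leq C\kappa\left|\xi-\tfrac{i\pi}{2}\right|^{4}.
\]
Therefore the path passes below $\frac{i\pi}{2}-\Theta_{k}$ and can be used to compute $M\ell(\Theta_{k})$, and $|u-\tanh(t+\Theta_{k})|\leq C\kappa$ all along it. The monotonicity of $\Im t$ gives $\int|\chi\ell|\,|dt|\leq C$, and (iii) follows.
\end{proof}

\section{\label{sec4}Results for small $\varepsilon$}

We come now to the main theorem.

\begin{theorem}
\label{main}Let $\lambda>0$, and let $g_{0}$ be a continuous $2\pi$-periodic function which has a zero and satisfies $\max|g_{0}|\leq2(\lambda/3)^{3/2}$. For each $\eta>0$ there is an $\varepsilon_{0}>0$ such that, for every $\varepsilon\in(0,\varepsilon_{0})$, there is a $2\pi$-periodic $C^{\infty}$ function $g$ with $\max|g-g_{0}|<\eta$ for which the following holds.

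The period map of (\ref{duf}) has a compact connected invariant region bounded by four disjoint real analytic closed curves. On this region it is Bernoulli with respect to normalized area, its upper Lyapunov exponent is at least $\log5$ almost everywhere, and its metric entropy is at least $\log5$. On the interior of the region it is topologically conjugate to the map induced by $A$ on $\mathbb{T}^{\ast}/\pm1$.
\end{theorem}

\begin{remark}
The hypothesis holds for $g_{0}=\cos t$ exactly when $\lambda\geq\lambda_{0}$, and for $g_{0}=0$ with any $\lambda>0$. All solutions starting in the region are bounded on $(-\infty,\infty)$, and the periodic ones are dense among them. The proof gives a region whose diameter in the $(u,\varepsilon u')$ plane is of order $\varepsilon$.
\end{remark}

The proof occupies the rest of this section. We shall make the period map, in suitable affine coordinates, one of the maps $F$ of Proposition \ref{model}. The choices made in sections \ref{sec4.1} and \ref{sec4.2} depend only on $G$.

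\subsection{\label{sec4.1}Choice of the phases}

Let $D'$ be a closed round disc, slightly larger than $D$, near which $G$ is defined, and let $\mathcal{N}$ be given by Lemma \ref{approx} for $G$. For a large number $K$, let $\cA$ be the disjoint union of four copies of the cylinder
\[
\{\zeta\in\C/2\pi\mathbb{Z}:\ |\Im\zeta|\leq2.5/K\}.
\]
Points of different copies are at distance $1$. Define $z:\cA\rightarrow\C^{2}$ on the $i$th copy by $z(\zeta)=X_{i}+R_{i}(\cos\zeta,\sin\zeta)$, where $X_{i}$ and $R_{i}$ are the center and radius of $\Gamma_{i}$. If $K$ is large, then $z(\cA)$ lies in the interior of $\mathcal{N}$, the coordinates $(I,\alpha)$ are defined near $G(z(\cA))$, and
\begin{equation}
I\circ G\circ z=0,\qquad(\alpha\circ G\circ z)'\neq0\qquad\text{on }\cA. \label{nondeg}
\end{equation}
Also, the quadratic polynomial defining one circle does not vanish on the images of the other three cylinders.

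Let $\Delta=D'\cup z(\cA)$. By a \emph{chart} we mean a symmetric holomorphic map $\Psi=(\theta,q)$, defined near $\Delta$, such that $|\Im\theta|<3$ and $E_{+}\circ\Psi$ is the restriction of a map in $\cP$. A chart is injective and area-preserving. Its \emph{phase} is the function $\theta\circ z$ on $\cA$.

\begin{lemma}
\label{phases}For large $K$ there are charts $\Psi_{1},\dots,\Psi_{N_{0}}$ and $c>0$ such that the phases $\theta_{j}$ satisfy
\begin{gather}
\max_{j}|\Im\theta_{j}|>2.3\quad\text{on }\partial\cA, \label{ph1}\\
|\theta_{j}(w)-\theta_{j}(\zeta)|\geq c\dist(w,\zeta)\quad\text{if }w,\zeta\in\cA\text{ and }|\Im\theta_{j}(w)|\geq2. \label{ph2}
\end{gather}
\end{lemma}

\begin{proof}
For a function $h$ on the plane, write $h'$ for the derivative of $h\circ z$ at real $\zeta$. We claim that for each $X\in\Gamma$ there are a map $(h,\tilde h)\in\cP$ and a short closed arc $J\subset\Gamma$ such that
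\begin{equation}
|h'|<1.1\text{ on }\Gamma,\quad h'>0\text{ on }J,\quad|h'|<0.7\text{ on }\overline{\Gamma\setminus J},\quad h'>0.95\text{ at }X. \label{slopes}
\end{equation}
Take Euclidean coordinates centered at $X$ with the $x$ axis along the tangent, so that $dx/d\zeta$ equals the radius $R$ at $X$. Let $h=\nu y+\beta(x)\omega(y)$. Here $\nu>0$ is so small that $|\nu\,dy/d\zeta|<0.01$ on $\Gamma$. The cutoff $\omega$ equals $1$ near $0$, and its support is so short that it excludes the other points of $\Gamma$ on the $y$ axis. The function $\beta$ has compact support, $-0.1\leq R\beta'\leq1=R\beta'(0)$, and $\{R\beta'\geq\frac12\}$ is an interval. If the support of $\beta$ is short enough, then (\ref{slopes}) holds with $J$ the arc over this interval, and $h_{y}>\nu/2$ everywhere. Using $(x,h)$ as coordinates, put $\tilde h=-\int_{0}^{x}y_{h}\,dx$. Then $(h,\tilde h)$ is an area-preserving embedding. The conditions (\ref{slopes}) are open in $C^{1}$, so Lemma \ref{approx} proves the claim.

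By compactness, finitely many such maps $(h_{j},\tilde h_{j})$ have $\max_{j}h_{j}'>0.95$ on all of $\Gamma$. On $\cA$,
\[
\Im\left(Kh_{j}(z(\zeta))\right)=K\,\Im\zeta\;h_{j}'(\Re\zeta)+O(1/K).
\]
So for large $K$ the functions $Kh_{j}\circ z$ satisfy (\ref{ph1}). Their imaginary parts are less than $2.9$ in size everywhere, and less than $1.8$ outside the rectangle over $J_{j}$. On that rectangle their derivatives have positive real part. The last two facts imply (\ref{ph2}). Now fix $K$, take $\mu>0$ small, and define $\Psi_{j}$ by
\[
\theta=Kh_{j}+\tfrac12\log\left(1+2\mu\tilde h_{j}e^{-2Kh_{j}}\right),\qquad q=-h_{j}e^{2\theta}/\mu .
\]
The facts just listed persist for small $\mu$. Moreover $E_{+}\circ\Psi_{j}=(\frac12e^{2Kh_{j}}+\mu\tilde h_{j},\,-h_{j}/\mu)$, which is $(h_{j},\tilde h_{j})$ followed by a shear and a linear map.
\end{proof}

\bigskip

We fix these charts. We then fix $a$ so that $|\Re\theta|<a-3$ on $\Delta$ for each of them, and we fix $\chi$.

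\subsection{\label{sec4.2}A linear problem}

The next lemma is the point at which the poles are used. It says that any bounded holomorphic function on the domain cut out by the phases is nearly a sum of Melnikov potentials, on the whole of that domain.

\begin{lemma}
\label{linear}There are further charts $\Psi_{N_{0}+1},\dots,\Psi_{N}$, with $|\theta|\leq\frac14$ on $\Delta$, and a constant $C$ with the following property. Let $\Theta_{1},\dots,\Theta_{N}$ be symmetric functions, sufficiently close in $C^{2}(\cA)$ to the phases $\theta_{1},\dots,\theta_{N}$. Let $0.5\leq\rho\leq0.6$ and
\[
\Sigma=\{\zeta\in\cA:\ |\Im\Theta_{j}(\zeta)|<\tfrac{\pi}{2}+\rho\text{ for all }j\}.
\]
Assume that each $\Theta_{j}$ is holomorphic near those points of $\overline\Sigma$ where $|\Im\Theta_{j}|=\frac{\pi}{2}+\rho$. Let $f$ be symmetric and holomorphic near $\overline\Sigma$, with $|f|\leq1$. Then there are a real constant $b_{0}$ and symmetric functions $\ell_{j}$, holomorphic for $|\Im t|<\rho$, such that $|\ell_{j}(t)|\leq C(\rho-|\Im t|)^{-1/2}$ for $|\Re t|\leq a+3$, and
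\[
\Big|f-b_{0}-\sum_{j=1}^{N}M\ell_{j}(\Theta_{j})\Big|\leq\tfrac14\quad\text{on }\Sigma .
\]
\end{lemma}

\begin{proof}
Note that $2.07<\frac{\pi}{2}+\rho<2.18$. By (\ref{ph1}), $\overline\Sigma$ lies in a fixed compact subset $\cA'$ of the interior of $\cA$. Inequality (\ref{ph2}) holds for $\Theta_{j}$ with $c/2$ in place of $c$. Hence $\partial\Sigma$ consists of finitely many analytic arcs. We divide it into symmetric parts $\partial_{j}$, $j\leq N_{0}$, with $|\Im\Theta_{j}|=\frac{\pi}{2}+\rho$ on $\partial_{j}$. The function $\Theta_{j}$ maps $\partial_{j}$ in a bi-Lipschitz way into two bounded horizontal segments, so the length of $\partial_{j}$ is uniformly bounded. Cauchy's formula reads
\begin{equation}
f(\zeta)=\frac{1}{2\pi i}\sum_{j\leq N_{0}}\int_{\partial_{j}}f(w)\,\mathcal{K}(w,\zeta)\,dw,\qquad\zeta\in\Sigma, \label{cauchy}
\end{equation}
where $\mathcal{K}=\frac12\cot\frac{w-\zeta}{2}$ if $w$ and $\zeta$ are on the same cylinder, and $\mathcal{K}=0$ otherwise.

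For $\Im v=\pm(\frac{\pi}{2}+\rho)$ let
\[
l_{v}(t)=\frac{\pm1}{2\pi i\,(t+v\mp\frac{i\pi}{2})},
\]
which is holomorphic for $|\Im t|<\rho$. We claim that
\begin{equation}
Ml_{v}(\theta)=\frac{1}{v-\theta}+E(v,\theta), \label{residue}
\end{equation}
where $E$ is holomorphic in $\theta$ and uniformly bounded for $|\Re\theta|\leq a-1$, $|\Im\theta|\leq4$. Take the upper sign. For $\Im\theta>\frac{\pi}{2}$, $Ml_{v}(\theta)$ is the integral along the real axis plus the residue term $2\pi i\,l_{v}(\frac{i\pi}{2}-\theta)=1/(v-\theta)$. For $\Im\theta<-\frac{\pi}{2}$ the residue term is $-1/(v-\theta-i\pi)$, which is at most $1/\rho$ in size. The integral along the real axis is bounded, as we see near $\Im\theta=\pm\frac{\pi}{2}$ by bending the path a distance $\frac14$ away from the pole of $\tanh$. This proves the claim.

For $j\leq N_{0}$ define
\[
\ell_{j}(t)=\frac{1}{2\pi i}\int_{\partial_{j}}f(w)\,\Theta_{j}'(w)\,l_{\Theta_{j}(w)}(t)\,dw .
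\]
Changing to the variable $v=\Theta_{j}(w)$, we get $|\ell_{j}(t)|\leq C\log\frac{2}{\rho-|\Im t|}$, which is better than required. By (\ref{residue}), for $\zeta\in\Sigma$,
\[
M\ell_{j}(\Theta_{j}(\zeta))=\frac{1}{2\pi i}\int_{\partial_{j}}f(w)\left[\frac{\Theta_{j}'(w)}{\Theta_{j}(w)-\Theta_{j}(\zeta)}+\Theta_{j}'(w)E(\Theta_{j}(w),\Theta_{j}(\zeta))\right]dw .
\]
Let $\tau=\max_{j}\|\Theta_{j}-\theta_{j}\|_{C^{2}}$. The function $d=\Theta_{j}-\theta_{j}$ is complex differentiable at each $w\in\partial_{j}$, so Taylor's theorem gives
\[
d'(w)\left(\theta_{j}(w)-\theta_{j}(\zeta)\right)-\theta_{j}'(w)\left(d(w)-d(\zeta)\right)=O\left(\tau\dist(w,\zeta)^{2}\right).
\]
Together with (\ref{ph2}), this shows that the bracket is within $O(\tau)$ of
\[
\frac{\theta_{j}'(w)}{\theta_{j}(w)-\theta_{j}(\zeta)}+\Theta_{j}'(w)E(\Theta_{j}(w),\theta_{j}(\zeta)).
\]
By (\ref{ph2}) again, this expression differs from $\mathcal{K}(w,\zeta)$ by a uniformly bounded function which is holomorphic in $\zeta$ on all of $\cA$. Comparing with (\ref{cauchy}), we obtain
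\begin{equation}
f-\sum_{j\leq N_{0}}M\ell_{j}(\Theta_{j})=r+O(\tau)\quad\text{on }\Sigma, \label{rem}
\end{equation}
where $r$ is holomorphic on $\cA$ and $|r|\leq C_{0}$. The constant $C_{0}$ depends only on the choices made in section \ref{sec4.1}. Averaging with the conjugate identity, we may assume that $r$ and the $\ell_{j}$ are symmetric.

\bigskip

It remains to remove $r$. Because $r$ is holomorphic on a larger domain, finitely many parameters suffice. On the $i$th cylinder, divide $r$ by the product of the quadratics defining the other three circles, and expand the quotient in a Fourier series. The series converges on $\cA'$ at a geometric rate which is independent of $r$, and $\cos\zeta$ and $\sin\zeta$ are affine functions of $z(\zeta)$. Truncate, multiply back by the quadratics, and add the four results. This gives a real polynomial $V(x,y)$ with $|V\circ z-r|\leq\frac{1}{16}$ on $\cA'$. Its coefficients are uniformly bounded, and its degree is at most some $d_{0}$ which is independent of $r$.

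Let $N=N_{0}+d_{0}+1$. For $N_{0}<j\leq N$ define $\Psi_{j}$ by
\[
E_{+}\circ\Psi_{j}(x,y)=\left(\tfrac12+\mu(x+jy),\ y/\mu\right),\qquad\theta=\tfrac12\log(1+2\mu(x+jy)),
\]
with $\mu$ so small that $|\theta|\leq\frac14$ on $\Delta$. Each monomial of degree at most $d_{0}$ is a sum of real polynomials in the $d_{0}+1$ forms $x+jy$, and hence a sum of symmetric entire functions of the new phases. Apply Lemma \ref{dense} to these finitely many functions. We get real polynomials $\ell_{j}$, $j>N_{0}$, of bounded degree and with bounded coefficients, and a constant $b_{0}$, such that
\[
\Big|r-b_{0}-\sum_{j>N_{0}}M\ell_{j}(\theta_{j})\Big|\leq\tfrac18\quad\text{on }\cA'.
\]
Replacing $\theta_{j}$ by $\Theta_{j}$ here costs $O(\tau)$. With (\ref{rem}), this proves the lemma for small $\tau$.
\end{proof}

\bigskip

We now fix $b$ so that every $\Psi_{j}(\Delta)$ lies in the interior of $\mathcal{Z}$, and we write $P_{j}=E_{+}\circ\Psi_{j}\in\cP$.

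\subsection{\label{sec4.3}Construction of the forcing}

Choose a smooth $2\pi$-periodic $g_{1}$ with $|g_{1}-g_{0}|<\eta/3$ and $\max|g_{1}|<2(\lambda/3)^{3/2}$ which vanishes on an interval $[t_{0},t_{1}]$. Let $U(t)$ be the middle root of $U^{3}-\lambda U+g_{1}(t)=0$. It is smooth, satisfies $3U^{2}<\lambda$, and vanishes on $[t_{0},t_{1}]$. It is an exact solution of (\ref{duf}) for the forcing $g_{1}+\varepsilon^{2}U''$. We shall add to this forcing a string of blocks beginning at $t_{0}$, taking $\eta_{1}=2\lambda^{-3/2}\eta/3$ in the definition of a block.

\bigskip

Let $\gamma>0$ be small. For $j=1,\dots,N$ in turn we use the following five blocks:

\begin{quote}
a block approximating $P_{j}$; a framed passage with a function $k_{j}$ still to be chosen; a block for $-\id$; a framed passage with $k=0$; a block approximating $P_{j}^{-1}\circ(-\id)$.
\end{quote}

\noindent The first and last come from Proposition \ref{attain}. For complex data we interpret the two passages by means of Lemma \ref{pole}. Since $k=0$ has width $2$, the map $\Pi_{0}$ is holomorphic on all of $\mathcal{Z}$, and $\Pi_{0}=\id+O(\kappa)$. The second passage undoes the change from $E_{+}$ to $E_{-}$ made by the first, because
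\[
-E_{-}(Z)=E_{+}(-Z),\qquad-E_{-}(-Z)=E_{+}(Z).
\]
The map $E_{+}$ is only locally invertible. For a point $X$ near $\Delta$ we use in (\ref{frame}) the branch near $\Psi_{j}(X)$ for the first passage, and the branch near $-\Psi_{j}(X)$ for the second. Choose the approximations good enough, and then choose $\kappa<\gamma$ small enough. For all small $\delta$ the map of the five blocks then has the form
\[
B_{j}^{+}\circ\Pi_{k_{j}}\circ B_{j}^{-}.
\]
Here $B_{j}^{-}$ is within $\gamma$ of $\Psi_{j}$ near $\Delta$, and $B_{j}^{+}$ is within $\gamma$ of $\Psi_{j}^{-1}$ near $\Psi_{j}(\Delta)$, on complex neighborhoods which do not depend on $\gamma$. Both are symmetric, holomorphic, area-preserving and independent of $k_{j}$.

After these $5N$ blocks we place one whose map is within $\gamma/2$ of $G$, both in $C^{2}(D')$ and on $\mathcal{N}$. It exists by Lemma \ref{approx} and Proposition \ref{attain}.

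\bigskip

We still have to get through the rest of the period. In the time scale of (\ref{res}), the linearization about $U$ is $v''+\omega^{2}v=0$, with $\omega^{2}=2-6U^{2}/\lambda>0$. The logarithm of $v'^{2}+\omega^{2}v^{2}$ changes by no more than the total variation of $\log\omega^{2}$, which does not depend on $\varepsilon$. So the fundamental matrices over subintervals of a period are bounded, uniformly in $\varepsilon$. This has two consequences. First, on a given ball the flow about $U$, written for the deviation divided by $\delta$, is within $O(\delta/\varepsilon)$ of its linearization for a whole period. Second, the monodromy matrices $Y_{\varepsilon}$ over the full period beginning at $t_{0}$ lie in a compact subset of $SL(2,\R)$. We end the string with an affine block, taken from a fixed finite list, whose limiting matrix is close to $Y_{\varepsilon}^{-1}$.

The string has length $L+n\log(1/\delta)$ with $n\geq1$, where $L$ takes finitely many values. Given a small $c_{1}>0$, we can choose $\delta\in[e^{-5}c_{1}\varepsilon,\,c_{1}\varepsilon]$ so that this length is a multiple of $\pi\sqrt2$, the period of $v''=-2v$. The interval $[t_{0},t_{1}]$ has rescaled length of order $1/\varepsilon$, so for small $\varepsilon$ the string fits inside it. The linearized flow over the remainder of the period is then exactly $Y_{\varepsilon}$. Thus the last block and the remainder together give a map as close to the identity as we wish on a given ball, provided that the list is fine enough and $c_{1}$ and $\varepsilon$ are small.

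\bigskip

To sum up, for each $\gamma>0$ and all sufficiently small $\varepsilon$ we have a family of forcings $g$, depending on $k=(k_{1},\dots,k_{N})$, with $|g-g_{0}|<\eta$ when $\|k\|=\max\|k_{j}\|\leq1$. In the coordinates $(u,u')/\delta$ of (\ref{res}), the period map beginning at $t_{0}$ is given near $D$ by
\begin{equation}
F_{k}=\tilde G\circ\left(B_{N}^{+}\circ\Pi_{k_{N}}\circ B_{N}^{-}\right)\circ\dots\circ\left(B_{1}^{+}\circ\Pi_{k_{1}}\circ B_{1}^{-}\right). \label{Fk}
\end{equation}
The map $\tilde G$ is symmetric, holomorphic, area-preserving and independent of $k$. It is within $\gamma$ of $G$ in $C^{2}(D')$ and on $\mathcal{N}$. From now on, constants $C$ do not depend on $\gamma$, $\varepsilon$ or $k$. By Lemma \ref{pole}(i),
\begin{equation}
\|F_{k}-G\|_{C^{2}(D)}\leq C(\gamma+\|k\|). \label{close}
\end{equation}

\subsection{\label{sec4.4}Exact invariance of the circles}

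\begin{proposition}
\label{exact}If $\gamma$ is small enough, then there is a $k$ of width $\frac12$, with $\|k\|\leq C\gamma$, such that $F_{k}(\Gamma_{i})=\Gamma_{i}$ for $i=1,\dots,4$.
\end{proposition}

\begin{proof}
Formula (\ref{Fk}) defines $F_{k}\circ z$ on all of $\cA$. Let $I_{k}(\zeta)$ and $\alpha_{k}(\zeta)$ be the coordinates of $F_{k}(z(\zeta))$. Let $\Theta_{j,k}(\zeta)$ be the value of $\Theta_{k_{j}}$ at the point to which $\Pi_{k_{j}}$ is applied in (\ref{Fk}). By Lemma \ref{pole}(i), these functions are within $C(\gamma+\|k\|)$ of $0$, $\alpha\circ G\circ z$ and $\theta_{j}$ in $C^{2}(\cA)$, and their values are uniformly Lipschitz in $k$. Put
\[
\Sigma(k,\rho)=\{\zeta\in\cA:\ |\Im\Theta_{j,k}(\zeta)|<\tfrac{\pi}{2}+\rho\text{ for all }j\}.
\]
This set contains the real points of $\cA$. If $k$ has width $\rho$, then $I_{k}$ and $\alpha_{k}$ are holomorphic on it, and so is $\Theta_{j,k}$ where $|\Im\Theta_{j,k}|>2$. By (\ref{nondeg}), $|\alpha_{k}'|$ is bounded below there. We want $I_{k}=0$, and we measure the error by a primitive of $I_{k}\alpha_{k}'$.

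\bigskip

We first compute how this error varies. Let $k$ and $\ell$ have width $\rho$, use the forcing $k+\sigma\ell$, and let $\zeta\in\Sigma(k+\sigma\ell,\rho)$. Consider the area form evaluated on the derivatives of the solution with respect to $\zeta$ and $\sigma$. It is zero at the start, and it is preserved by $B_{j}^{\pm}$ and $\tilde G$. In the passage with $k_{j}+\sigma\ell_{j}$, (\ref{pass}) gives
\[
\frac{d}{dt}\left(\theta_{\zeta}q_{\sigma}-q_{\zeta}\theta_{\sigma}\right)=\theta_{\zeta}\,\chi\ell_{j}\sech^{2}\xi=\partial_{\zeta}(\chi\ell_{j}u).
\]
Let $\Lambda=\sum_{j}\int\chi\ell_{j}u\,dt$, the integrals being taken along the paths of Lemma \ref{pole}(ii). Then $I_{\zeta}\alpha_{\sigma}-\alpha_{\zeta}I_{\sigma}=\Lambda_{\zeta}$, or equivalently
\begin{equation}
\partial_{\sigma}(I\alpha_{\zeta})=\partial_{\zeta}(I\alpha_{\sigma}-\Lambda). \label{var}
\end{equation}

\bigskip

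Now let
\[
s_{n}=\frac{1}{60(n+1)^{2}},\qquad\rho_{0}=0.6,\qquad\rho_{n+1}=\rho_{n}-3s_{n},\qquad e_{n}=2^{-n}C_{1}\gamma,
\]
so that $\rho_{n}>\frac12$ for all $n$. We construct inductively $k^{n}$ of width $\rho_{n}$, and a symmetric holomorphic function $f_{n}$ on $\Sigma_{n}=\Sigma(k^{n},\rho_{n})$, such that
\begin{equation}
f_{n}'=I_{k^{n}}\alpha_{k^{n}}',\qquad|f_{n}|\leq e_{n},\qquad\|k^{n+1}-k^{n}\|\leq Ce_{n}s_{n}^{-5}. \label{ind}
\end{equation}
The last bound keeps $\|k^{n}\|\leq C\gamma$. So for small $\gamma$, Lemmas \ref{pole} and \ref{linear} apply at every step with the same constants.

We start with $k^{0}=0$. Then $I_{0}\alpha_{0}'$ is holomorphic and $O(\gamma)$ on all of $\cA$. Its integral around the $i$th real circle is the area enclosed by $F_{0}(\Gamma_{i})$ minus $\pi R_{i}^{2}$. This is zero, since $F_{0}$ is an area-preserving embedding of $D$. So there is a symmetric primitive $f_{0}$ with $|f_{0}|\leq C_{1}\gamma$, and this fixes $C_{1}$.

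Suppose that $k^{n}$ and $f_{n}$ have been found, and write $s=s_{n}$, $e=e_{n}$. Apply Lemma \ref{linear} to $f_{n}/e$, with $\Theta_{j}=\Theta_{j,k^{n}}$ and $\rho=\rho_{n}-s$. We get $b_{0}$ and functions $\ell_{j}$ with $|\ell_{j}|\leq Ce(\rho_{n}-s-|\Im t|)^{-1/2}$ and
\begin{equation}
\Big|f_{n}-b_{0}-\sum_{j}M\ell_{j}(\Theta_{j,k^{n}})\Big|\leq\frac e4\quad\text{on }\Sigma(k^{n},\rho_{n}-s). \label{quarter}
\end{equation}
Multiply $\ell_{j}$ by an even cutoff in $\Im t$ which is $1$ for $|\Im t|\leq\rho_{n}-2s$ and $0$ for $|\Im t|\geq\rho_{n}-\frac32s$. By Cauchy's estimates the result $\tilde\ell$ has $\|\tilde\ell\|\leq Ces^{-5}$. For $0\leq\sigma\leq1$ let $k(\sigma)=k^{n}+\sigma\tilde\ell$, which has width $\rho_{n}-2s$, and set $k^{n+1}=k(1)$.

As $\sigma$ varies, the functions $\Theta_{j,k(\sigma)}$ move by at most $Ces^{-5}$. This is less than $s$, for every $n$, if $\gamma$ is small. Hence
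\[
\Sigma_{n+1}\subset\Sigma(k(\sigma),\rho_{n}-2s)\quad\text{for }0\leq\sigma\leq1 .
\]
On $\Sigma_{n+1}$ we may therefore use (\ref{var}), with paths along which $\tilde\ell=\ell$. It shows that
\[
f_{n+1}=f_{n}-b_{0}+\int_{0}^{1}\left(I\alpha_{\sigma}-\Lambda\right)d\sigma
\]
is a symmetric holomorphic primitive of $I_{k^{n+1}}\alpha_{k^{n+1}}'$.

We estimate $f_{n+1}$ on $\Sigma_{n+1}$. Each point of this set is the center of a disc of radius $s/C$ contained in $\Sigma_{n}$. So $|f_{n}'|\leq Ce/s$, and hence $|I_{k^{n}}|\leq Ce/s$. By the Lipschitz dependence on $k$, both $|I|$ and $|\alpha_{\sigma}|$ are at most $Ces^{-5}$ for all $\sigma$. Next, Lemma \ref{pole}(iii) gives
\[
\Big|\Lambda-\sum_{j}M\ell_{j}(\Theta_{j,k(\sigma)})\Big|\leq C\gamma e .
\]
For $|\Im\theta|\leq\frac{\pi}{2}+\rho_{n}-2s$ we have $|(M\ell_{j})'|\leq Ces^{-2}$, since the path can be kept at distance $s/C$ from the poles. So replacing $k(\sigma)$ by $k^{n}$ in the last sum costs at most $Ce^{2}s^{-7}$. Combining these bounds with (\ref{quarter}), we find that
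\[
|f_{n+1}|\leq e\left(\tfrac14+C\gamma+Ces^{-10}\right).
\]
Since $\sup_{n}e_{n}s_{n}^{-10}\leq C\gamma$, the right side is at most $e/2$ when $\gamma$ is small. This completes the induction.

\bigskip

By (\ref{ind}), $k^{n}$ converges in $C^{4}$ to a symmetric $k$ of width $\frac12$ with $\|k\|\leq C\gamma$. At real $\zeta$ we have $|I_{k^{n}}|\leq Ce_{n}/s_{n}\rightarrow0$, so $I_{k}=0$ there. Thus $F_{k}$ embeds each circle $\Gamma_{i}$ in itself, and therefore maps it onto itself.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\gamma$ so small that Proposition \ref{exact} applies and that (\ref{close}) makes $F_{k}$ as close to $G$ as Proposition \ref{model} requires. Let $\varepsilon$ be small enough for the construction of section \ref{sec4.3}, and take $k$ from Proposition \ref{exact}. Each $k_{j}$ is real and analytic near the support of $\chi$, so $g$ is real and $C^{\infty}$. For real data all the paths are real, so $F_{k}$ is the true period map on $D$. Proposition \ref{model} gives the conclusions for the period map beginning at $t_{0}$. The period map beginning at any other time is conjugate to this one by the flow, which is analytic and area-preserving.
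\end{proof}

\section{\label{sec5}Conclusion}

\subsection{How special is the forcing?}

Very little is asked of $g_{0}$. No symmetry or monotonicity is used. The bound on $|g_{0}|$ provides a center at which solutions can wait, and the zero provides a time at which the two saddles are joined.

The function $g$, on the other hand, is special. It depends on $\varepsilon$, and it is close to $g_{0}$ only in the uniform norm, because the added blocks vary on the time scale $\varepsilon$. The boundary of the ergodic region consists of saddle connections, and we expect a typical further change of $g$ to break them. We have not proved that the metric entropy is positive for $g=\cos t$ itself, nor that an ergodic region can have a size independent of $\varepsilon$.

\subsection{Summary of the argument}

In section \ref{sec2} we describe an area-preserving map which remains Bernoulli on a disc with three holes under all small perturbations that keep the four boundary circles invariant. We also show that it can be approximated by compositions of shears, including on a complex neighborhood of the circles.

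\bigskip

In section \ref{sec3} we show that small forcings of Duffing's equation reproduce any composition of shears, approximately and at a small scale. A passage along the separatrix is then continued to complex data, as far as the pole of the solution stays in the strip where the forcing is holomorphic.

\bigskip

In section \ref{sec4} finitely many passages are arranged so that the limits of these continuations enclose the four circles. Cauchy's formula then solves the linearized problem, and an iteration makes the circles exactly invariant. The construction takes a time of order $\varepsilon\log(1/\varepsilon)$, and so for small $\varepsilon$ it fits into one period.

\begin{thebibliography}{99}

\bibitem{ach}S. Ai, X. Chen and S. P. Hastings, Layers and spikes in non-homogeneous bistable reaction-diffusion equations, Trans. Amer. Math. Soc. 358 (2006), 3169--3206.

\bibitem{ah}S. Ai and S. P. Hastings, A shooting approach to layers and chaos in a forced Duffing equation, J. Differential Equations 185 (2002), 389--436; arXiv:math/0105043.

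\bibitem{ampp}S. B. Angenent, J. Mallet-Paret and L. A. Peletier, Stable transition layers in a semilinear boundary value problem, J. Differential Equations 67 (1987), 212--242.

\bibitem{ber}P. Berger, Coexistence of chaotic and elliptic behaviors among analytic, symplectic diffeomorphisms of any surface, arXiv:2105.08354.

\bibitem{bt}P. Berger and D. Turaev, On Herman's positive entropy conjecture, Adv. Math. 349 (2019), 1234--1288.

\bibitem{bdp}A. Boscaggin, W. Dambrosio and D. Papini, Asymptotic and chaotic solutions of a singularly perturbed Nagumo-type equation, Nonlinearity 28 (2015), 3465--3485.

\bibitem{bil}Density of positive metric entropy in convex billiards, preprint, arXiv:2612.45986.

\bibitem{dl}V. Donnay and C. Liverani, Potentials on the two-torus for which the Hamiltonian flow is ergodic, Comm. Math. Phys. 135 (1991), 267--302.

\bibitem{fmt}P. Felmer, S. Mart\'{\i}nez and K. Tanaka, High-frequency chaotic solutions for a slowly varying dynamical system, Ergodic Theory Dynam. Systems 26 (2006), 379--407.

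\bibitem{gel}V. G. Gelfreich, A proof of the exponentially small transversality of the separatrices for the standard map, Comm. Math. Phys. 201 (1999), 155--216.

\bibitem{kat}A. Katok, Bernoulli diffeomorphisms on surfaces, Ann. of Math. 110 (1979), 529--547.

\bibitem{kps}B. Kazandjian, E. Pozzoli and M. Sigalotti, Orbits and attainable Hamiltonian diffeomorphisms of mechanical Liouville equations, arXiv:2509.24960.

\bibitem{mos1}J. Moser, On the volume elements on a manifold, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{mos2}J. Moser, On a theorem of Anosov, J. Differential Equations 5 (1969), 411--440.

\bibitem{oai}OpenAI, Positive metric entropy for the standard map at large parameters, preprint (2026), github.com/openai/math.

\bibitem{pes}Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, Russian Math. Surveys 32 (1977), no. 4, 55--114.

\bibitem{prz}F. Przytycki, Examples of conservative diffeomorphisms of the two-dimensional torus with coexistence of elliptic and stochastic behaviour, Ergodic Theory Dynam. Systems 2 (1982), 439--463.

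\bibitem{sli}S. Slijep\v{c}evi\'{c}, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.

\bibitem{tur}D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, Nonlinearity 16 (2003), 123--135.

\bibitem{ush}S. Ushiki, Sur les liaisons-cols des syst\`{e}mes dynamiques analytiques, C. R. Acad. Sci. Paris 291 (1980), 447--449.

\end{thebibliography}

\end{document}
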